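# Lagrangian states become random waves: logarithmic times and non-generic phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed negatively curved manifold. For almost every smooth phase $\phi$, the unperturbed Schrödinger evolution of $ae^{i\phi/h}$ converges locally to a Gaussian random wave at all times $1\ll t\le c|\log h|$. For monochromatic states we also remove the genericity assumption in two cases: on hyperbolic manifolds for $t=o(|\log h|)$, and on all negatively curved surfaces for $t\le c\log|\log h|$.

## 1. Introduction

Let $(X,g)$ be a closed connected manifold of dimension $d\ge2$ with negative sectional curvature, and let $U_h(t)=e^{ith\Delta/2}$. A *Lagrangian state* is $f_h=ae^{i\phi/h}$, where $\Omega\subset X$ is open and $\phi\in C^\infty(\Omega;\mathbb R)$, $a\in C_c^\infty(\Omega)$ do not depend on $h$. It is *monochromatic* if $|d\phi|\equiv1$. Define a measure $\lambda$ on $\mathbb R^d$ by
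$$\int G\,d\lambda=\frac1{\operatorname{Vol}X}\int_\Omega|a(y)|^2\int_{S^{d-1}}G(|d\phi(y)|\omega)\,d\omega\,dy,$$
where $d\omega$ is the uniform probability measure. Let $\mathbb P_\lambda$ be the law on $C^\infty(\mathbb R^d)$ of the circular complex Gaussian field with covariance $\int e^{i\xi\cdot(\mathbf y-\mathbf y')}d\lambda(\xi)$. For monochromatic states this is Berry's random wave [Be].

Fix $\alpha\in(\frac12,1)$ and an open set $\mathcal U\subset X$ with a smooth orthonormal frame near $\overline{\mathcal U}$. The frame identifies tangent and cotangent spaces with $\mathbb R^d$. Let $\mu_{h,x}[u]$ be the law of the function $\mathbf y\mapsto u(\exp_{x'}(h\mathbf y))$, where $x'$ is uniform in $B(x,h^\alpha)$.

**Definition.** The state $f_h$ has the *random wave property along $t_h$* if, as $h\to0$, $\mu_{h,x}[U_h(t_h)f_h]\to\mathbb P_\lambda$ weakly, in measure with respect to $x\in\mathcal U$.

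Averaging over $x$ then shows that $\mathbb P_\lambda$ is the local weak limit of $U_h(t_h)f_h$ in the sense of [IR, IV].

### Previous results

- Schubert [S] proved phase-space equidistribution up to times $c|\log h|$ for states transverse to the stable directions.
- Ingremeau and Rivera [IR] obtained the Gaussian limit for a residual set of transverse phases, taking first $h\to0$ and then $t\to\infty$. They suggested that times $c\log|\log h|$ might be reachable for almost every phase.
- Ingremeau and Vogel [IV] conjectured the Gaussian limit for every transverse phase and all $1\ll t_h\le c|\log h|$. They proved it for $t_h=o(|\log h|)$ and monochromatic states close to the unstable directions, after adding an $h$-dependent random perturbation to the Laplacian.

For the unperturbed equation, I know of no previous Gaussian limit with an explicit growth rate of $t_h$, and none without genericity.

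### New results

We parametrize phases by functions $w$ on a compact manifold $\Sigma$, in one of two ways.

**(P)** $\Sigma=\Omega=X$ and $\phi_w=w$. The reference function $w_0\in C^\infty(X)$ is arbitrary.

**(M)** $\Sigma\subset X$ is a compact hypersurface, possibly with boundary, with unit normal $\nu$, and $w_0\in C^\infty(\Sigma)$ satisfies $|dw_0|<1$. Put
$$\Gamma_w(q,s)=\exp_q\big(s(\nabla w+\sqrt{1-|dw|^2}\,\nu)\big).$$
Take $0<s_0<\frac12\operatorname{inj}X$ such that $\Gamma_{w_0}$ embeds $\Sigma\times[-s_0,s_0]$, and let $\overline\Omega$ lie in the interior of the image. For $w$ close to $w_0$ in $C^2$, the formula $\phi_w(\Gamma_w(q,s))=w(q)+s$ defines a monochromatic phase on $\Omega$, as in [IR].

**Theorem 1 (almost every phase).** *In both cases there are a constant $c>0$ and an $h$-independent probability measure on $C^\infty(\Sigma)$, supported in any prescribed neighbourhood of $w_0$, such that the following holds for almost every $w$. For every $a\in C_c^\infty(\Omega)$, the state $ae^{i\phi_w/h}$ has the random wave property along every $t_h\to\infty$ with $t_h\le c|\log h|$. The constant $c$ depends only on $X$, $\alpha$ and a bound for $|d\phi_w|$.*

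The measure is given by the explicit series (3.1), and no transversality is assumed. In case (P) the law of $w-w_0$ can be taken independent of $w_0$, so the conclusion is prevalent in the sense of [HSY].

In the next two theorems $f_h$ is *any* monochromatic state such that the graph of $d\phi$ is transverse to the stable directions over almost every point of $\{a\ne0\}$.

**Theorem 2 (hyperbolic manifolds).** *If $X$ has curvature $-1$, then $f_h$ has the random wave property along every $t_h\to\infty$ with $t_h=o(|\log h|)$.*

**Theorem 3 (surfaces).** *If $d=2$, there is $c=c(X)>0$ such that $f_h$ has the random wave property along every $t_h\to\infty$ with $t_h\le c\log|\log h|$.*

Theorem 1 proves the conjecture of [IV] in its full time range for almost every phase. Theorem 2 gives the time range of [IV] with neither noise nor genericity. I do not prove the full conjecture, which asks for every phase, every metric and times $c|\log h|$ simultaneously. Also, convergence here is in measure in $x$, whereas the iterated limit in [IR] is taken at individual points.

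**Conventions.** We write $t=t_h$, and estimates are asserted for large $t$. In $e^{\pm Ct}$, the constant $C$ depends only on $X$ and a bound for $|d\phi|$. Other constants may depend on all fixed data, but not on $h,t,x$. We write $\Phi^t$ for the Hamiltonian flow of $|\xi|^2/2$ and $\tilde X$ for the universal cover. We put $d'=d-1$ for monochromatic phases and $d'=d$ otherwise, so that $\dim\Sigma=d'$.

## 2. Reduction to a sum of plane waves

### 2.1 Geometry

Let $\kappa_t(y)=\gamma_y(t)=\exp_y(t\nabla\phi(y))$ and $D_t=|\det d\kappa_t|$. A *$\phi$-field* is a Jacobi field along $\gamma_y$ with $J'(0)=\nabla^2\phi\,J(0)$. Equivalently, $J(t)=d\kappa_tJ(0)$.

For monochromatic $\phi$, the $\phi$-fields split into multiples of $\dot\gamma_y$ and normal fields. We call $y$ *regular* if no nonzero normal $\phi$-field is bounded on $t\ge0$. This is exactly transversality to the stable directions. For other $\phi$, we call $y$ regular if $d\phi(y)\neq0$ and no nonzero $\phi$-field is bounded on $t\geq0$.

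Jacobi fields vanishing at time $t$ satisfy $J'(0)=-\mathsf S_tJ(0)$. Here $\mathsf S_t$ is symmetric, depends only on $(y,d\phi(y))$, and equals $1/t$ on $\nabla\phi$. It converges locally uniformly on $\{d\phi\ne0\}$ to a continuous $\mathsf S_\infty$, and the bounded Jacobi fields are those with $J'(0)=-\mathsf S_\infty J(0)$ [E]. Thus, when $d\phi(y)\ne0$,
$$y\text{ is regular}\iff\nabla^2\phi+\mathsf S_\infty\text{ is invertible (on }\nabla\phi^\perp\text{ in the monochromatic case).}\tag{2.1}$$
In particular the regular set is open.

Let $K$ be a compact set of regular points. Write $K\cap\kappa_t^{-1}(x)=\{y_1,\dots,y_N\}$ and $(x,\xi_j)=\Phi^t(y_j,d\phi(y_j))$.

**Lemma 2.1.** *There is $r_0>0$ such that the following hold for large $t$.*

1. *Each $y_j$ extends to a $C$-Lipschitz inverse branch of $\kappa_t$ on $B(x,r_0)$. The function $\phi_j=(\phi+\frac t2|d\phi|^2)\circ y_j$ satisfies $d\phi_j(x)=\xi_j$ and $0\le\nabla^2\phi_j\le C$.*
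2. *The $y_j$ are $e^{-Ct}$-separated, and so are the $\xi_j$. Hence $N\le e^{Ct}$.*
3. *The lift of $\kappa_t$ to $\tilde X$ is injective on balls of radius $r_0$ centred over $K$.*

*Proof.* Since $|J|^2$ is convex, $\langle J,J'\rangle$ is nondecreasing, and it is eventually positive if $J$ is unbounded. By compactness there is $t_0$ such that, over a neighbourhood of $K$, $\langle J,J'\rangle(t)>0$ for $t\ge t_0$ and all nonzero $\phi$-fields (normal ones in the monochromatic case).

Hence $\|d\kappa_t^{-1}\|\le C$ for $t\geq t_0$, and path lifting gives the branches. The formula for $d\phi_j$ is the usual Hamilton–Jacobi identity. The Hessian $A=\nabla^2\phi_j$ satisfies $AJ=J'$, so $A\ge0$. It is bounded because of the Riccati equation $A'=-A^2-\mathrm{Rm}(\cdot,\dot\gamma)\dot\gamma$. This proves 1.

The maps $\Phi^{\pm t}$ are $e^{Ct}$-Lipschitz at bounded energy. So $y_j\circ\kappa_t$ is the identity on a ball of radius $e^{-Ct}$ about $y_j$, and 2 follows.

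For 3, the lift of $\kappa_{t_0}$ maps a small ball injectively into a ball on which the corresponding phase is convex. The squared distance between two trajectories is convex in $t$. It is positive at $t_0$ and has nonnegative derivative there, so it stays positive. ∎

**Lemma 2.2.** *If $\phi$ is monochromatic, then $\nabla^2\phi_j\ge k_*>0$ on $\nabla\phi_j^\perp$ and $|\nabla^m\phi_j|\le C_m$ for all $m\geq1$, uniformly on $B(x,r_0)$ and in large $t$. The same bounds hold for $r=\operatorname{dist}_{\tilde X}(y,\cdot)$ on $\{r\ge1\}$, uniformly in $y$.*

*Proof.* Up to additive constants, in both cases we follow a solution $\varphi$ of $|d\varphi|=1$ along a geodesic tangent to $V=\nabla\varphi$. At time $t_0$ (respectively, at $r=1$) the bounds hold by compactness. The Riccati equation and strict negativity of the curvature preserve $k_*\le A\le C$ on $V^\perp$, where $A=\nabla^2\varphi$.

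Let $m\ge3$ and $B=\nabla^m\varphi$. Differentiating $|d\varphi|^2=1$ and commuting derivatives gives
$$\nabla_VB+\sum_{l=1}^mA_{(l)}B=P_m.$$
Here $A_{(l)}$ acts on the $l$-th slot, and $P_m$ is a polynomial in lower derivatives of $\varphi$ and derivatives of the curvature. Since $B(V,\dots,V)=V^m\varphi=0$, the tensor $B$ is orthogonal to $V^{\otimes m}$. On that orthogonal complement $\sum A_{(l)}\ge k_*$. Hence $|B|'\le-k_*|B|+|P_m|$, and induction on $m$ concludes. ∎

**Lemma 2.3.** *On $K$ we have $D_t\ge ct^{d'}$, and $D_t\ge ce^{(d-1)t}$ for monochromatic phases in curvature $-1$. If $\operatorname{supp}a\subset K$, then, weakly and in measure in $x\in\mathcal U$,*
$$\sum_j\frac{|a(y_j)|^2}{D_t(y_j)}\,\delta_{\xi_j}\longrightarrow\lambda\qquad(t\to\infty).$$

*Proof.* For $x,y\in\tilde X$, let $\Theta(y,x)\ge1$ be the Jacobian of $\exp_y$ at $\exp_y^{-1}x$. It is symmetric, and equals $(\sinh r/r)^{d-1}$ in curvature $-1$. Subtracting from a $\phi$-field the Jacobi field with the same initial value that vanishes at time $t$ gives
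$$d\kappa_t=t\,(d\exp_y)_{t\nabla\phi}\circ(\nabla^2\phi+\mathsf S_t).$$
By (2.1), uniformly near $K$ and using lifts,
$$D_t(y)=t^{d'}\,\Theta(y,\kappa_ty)\,\beta(y)(1+o(1))\tag{2.2}$$
with $\beta$ continuous and positive. This gives the lower bounds.

The function $\log\Theta$ has bounded gradient on $\{r\ge1\}$. Indeed, $\partial_r\log(r^{d-1}\Theta)=\Delta r$, which is bounded. By Lemma 2.2, a unit angular displacement at radius $r$ has size at most $e^{-k_*(r-s)}$ at radius $s\in[1,r]$, and $\nabla\Delta r$ is bounded. Integrating in $s$ bounds the angular derivatives in $x$. Symmetry handles $y$.

For $G\in C_c^\infty(T^*X)$ put $\rho_t(x)=\sum_j|a(y_j)|^2D_t(y_j)^{-1}G(x,\xi_j)$. Let $K'$ be a compact regular neighbourhood of $K$. By (2.2) and Lemma 2.1, for each $\varepsilon>0$ there is $\delta>0$ such that, for large $t$,
$$\sup_{x'\in B(x,\delta)}|\rho_t(x')-\rho_t(x)|\le\varepsilon\sum_{y\in K'\cap\kappa_t^{-1}(x)}D_t(y)^{-1}.$$
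The right side has integral $\varepsilon\operatorname{Vol}K'$. So $\rho_t$ is $L^1$-close to its mollification at scale $\delta$, and it suffices to identify the weak limit of $\rho_t$.

That limit is the classical statement behind [S], and we recall Margulis's thickening argument for it. Lift $|a|^2dy$ to the graph of $d\phi$. Over $K$ this graph is a transversal to the stable foliation of $S^*X$ in the monochromatic case, and to the weak stable foliation of $T^*X\setminus0$ otherwise. These foliations are absolutely continuous, and the flow is mixing on each energy shell [A].

Spreading the measure along local leaves of small diameter $\delta$ therefore gives an absolutely continuous measure with the same energy distribution. Its push-forwards converge to the corresponding mixture of Liouville measures. Points of one local leaf stay $O(\delta)$-close in the future, so the original measure has the same limit. ∎

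### 2.2 WKB approximation

For smooth $b$ supported in $K$, put
$$W_tb(x)=\sum_j\mathfrak m(y_j)\,b(y_j)\,D_t(y_j)^{-1/2}e^{i\phi_j(x)/h}.$$
The fixed-time WKB theorem at non-focal points [MF] gives a locally constant unimodular Maslov factor $\mathfrak m$ and an integer $k_0\ge2$ such that
$$\|U_h(t_0)(be^{i\phi/h})-W_{t_0}b\|_{L^2}\le Ch\|b\|_{C^{k_0}}.$$
There are no caustics for $t\ge t_0$, and each term of $W_tb$ solves the eikonal and transport equations. Applying $ih\partial_t+h^2\Delta/2$ to a term therefore replaces its amplitude by $h^2/2$ times the Laplacian of that amplitude. The sum is $O(h^2e^{Ct}\|b\|_{C^2})$, because $\|\kappa_t\|_{C^3}\le e^{Ct}$ and $\|d\kappa_t^{-1}\|\le C$. Duhamel's formula gives
$$\|U_h(t)(be^{i\phi/h})-W_tb\|_{L^2}\le he^{Ct}\|b\|_{C^{k_0}}.\tag{2.3}$$

### 2.3 Characteristic functionals

For complex $\chi\in C_c^\infty(\mathbb R^d)$ put
$$F_\chi(f)=e^{i\operatorname{Re}\int f\chi},\qquad\hat\chi(\xi)=\int\chi(\mathbf y)e^{i\xi\cdot\mathbf y}d\mathbf y,\qquad v=\int|\hat\chi|^2d\lambda.$$
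Then $\int F_\chi\,d\mathbb P_\lambda=e^{-v/4}$. Define
$$\mathcal D_h(u,\tau)=\int_{\mathcal U}\Big|\int F_\chi\,d\mu_{h,x}[u]-\tau\Big|dx.$$
Fubini's theorem gives, uniformly in small $h$,
$$|\mathcal D_h(u,\tau)-\mathcal D_h(u',\tau')|\le C\|u-u'\|_{L^2}+C|\tau-\tau'|.\tag{2.4}$$

The random wave property follows once $\mathcal D_h(U_h(t)f_h,e^{-v/4})\to0$ for a countable dense set of $\chi$. Indeed, $\|(1-h^2\Delta)^kU_h(t)f_h\|_{L^2}\le C_k$ for all $k$, so the $x$-averages of the $\mu_{h,x}$ are tight on $C^\infty(\mathbb R^d)$. The laws of the random measures $\mu_{h,x}$ are then tight, and the $F_\chi$ identify every limit.

By (2.4) we may approximate $a$ in $L^2$. So if almost every point of $\{a\ne0\}$ is regular, we may assume $\operatorname{supp}a\subset K$.

Let $R=h^{\alpha-1}$, let $Y$ be uniform in $B(0,R)\subset\mathbb R^d$, and let $\mathbb E$ denote expectation in $Y$. Let $c_j$ be the $j$-th term of $W_ta(x)$, and set
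$$z_j=\hat\chi(\xi_j)\,c_j\,e^{i\xi_j\cdot Y},\qquad p_j=|z_j|^2,\qquad S=\operatorname{Re}\sum_jz_j.$$
If $x'=\exp_x(hY)$, then $\exp_{x'}(h\mathbf y)=\exp_x(h(Y+\mathbf y)+O(h^{1+\alpha}))$ for bounded $\mathbf y$. Taylor's formula, (2.3) and (2.4) give
$$\mathcal D_h(U_h(t)f_h,\tau)=\int_{\mathcal U}|\mathbb Ee^{iS}-\tau|\,dx+O\big(h^{2\alpha-1}e^{Ct}(1+\|a\|_{C^{k_0}})\big).\tag{2.5}$$
By Lemma 2.3, $\max p_j\to0$, and $\sum p_j\delta_{\xi_j}\to|\hat\chi|^2\lambda$ in measure. We also use
$$|\mathbb Ee^{i\zeta\cdot Y}|\le C/(R|\zeta|).\tag{2.6}$$

## 3. Proof of Theorem 1

Embed $\Sigma$ in a Euclidean space, and let $P_k$ be the monomials of degree at most $7$. For $n\ge1$ choose $\psi_{n,l}\in C^\infty(\Sigma;[0,1])$, with $1\le l\le M_n\le Cn^{d'}$, such that:

- their supports are disjoint and have diameter at most $C/n$;
- $\|\psi_{n,l}\|_{C^k}\le C_kn^{2k}$ for every $k$;
- the volume of $\Sigma\setminus\bigcup_l\{\psi_{n,l}=1\}$ tends to $0$.

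Cutoffs of coordinate cubes of side $1/n$ will do. With independent coefficients $\omega$ uniform in $[-1,1]$, and $\varepsilon_0>0$ small, put
$$w=w_0+\varepsilon_0\Big(\sum_k\omega_kP_k+\sum_{n\ge1}e^{-n^{1/4}}\sum_l\omega_{n,l}\psi_{n,l}\Big).\tag{3.1}$$
The series converges in $C^\infty$, uniformly in $\omega$.

Let $q_w:\Omega\to\Sigma$ be the identity in case (P) and the first component of $\Gamma_w^{-1}$ in case (M). For $w$ and $w+f$ in a small $C^2$ ball about $w_0$,
$$\operatorname{dist}(q_{w+f},q_w)\le C\|f\|_{C^1},\qquad|\phi_{w+f}-\phi_w-f\circ q_w|\le C\|f\|_{C^1}^2.\tag{3.2}$$
In case (M), the first bound holds because the $\Gamma_w$ are uniformly bi-Lipschitz and depend only on $dw$. The second follows because the linearized eikonal equation gives $\partial_s\phi_{w+sf}=f\circ q_{w+sf}$.

### Step 1. Almost surely, almost every point is regular

At a fixed point of $\Sigma$, the 2-jet of $w$ has a density. In case (P), (2.1) shows that this point is almost surely regular.

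In case (M), regularity is constant along trajectories. At $q\in\Sigma$ it means that the form $\nabla^2\phi_w+\mathsf S_\infty$ is nondegenerate on $T_q\Sigma$. This restriction equals $\nabla^2_\Sigma w(q)$ plus a function of $dw(q)$, so it is almost surely nondegenerate. Fubini's theorem concludes in both cases.

### Step 2. There are no four-wave resonances

**Lemma 3.1.** *There is $C_1$, depending only on $X$ and the bound for $|d\phi_w|$, such that for almost every $(w,x)$, every compact regular $K$ and all large $t$,*
$$|\xi_{j_1}+\xi_{j_2}-\xi_{j_3}-\xi_{j_4}|\ge e^{-C_1t}$$
*unless $\{j_1,j_2\}=\{j_3,j_4\}$ as multisets.*

*Proof.* The points $q_j=q_w(y_j)$ are $e^{-Ct}$-separated. In case (P) this is Lemma 2.1. In case (M), write $y_j=\Gamma_w(q_j,s_j)$ and $\eta=\operatorname{dist}(q_1,q_2)$. The point $\kappa_t\Gamma_w(q_1,s_2)$ is within $e^{Ct}\eta$ of $x$. Its distance to $x$ is exactly $|s_1-s_2|$, because $2s_0<\operatorname{inj}X$. Hence $\operatorname{dist}(y_1,y_2)\le e^{Ct}\eta$, and Lemma 2.1 applies again.

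Fix $x$. Let $\mathcal S\subset T_x^*X$ be a fixed ball containing all possible $\xi_j$ in case (P), and the unit sphere in case (M). Thus $\dim\mathcal S=d'$. Define $\varpi_t(\xi)\in T^*\Sigma$ as follows. In case (P) it is $\Phi^{-t}(x,\xi)$. In case (M) it is defined when $\Phi^{-t}(x,\xi)$ lies in a fixed small neighbourhood of the graph of $d\phi_{w_0}|_{\overline\Omega}$: follow the geodesic through the flow box to $\Sigma$, and restrict the covector to $T\Sigma$. This map is independent of $w$ and $e^{Ct}$-Lipschitz in $(t,\xi)$. Every branch satisfies $\varpi_t(\xi_j)=(q_j,dw(q_j))$.

Consider first four distinct indices. Let $T\in\mathbb N$ and $\delta=e^{-C_1T}$, and let $C_0$ exceed the separation exponents found above. Let $\mathcal R$ be the deterministic set of $(t,\xi_1,\dots,\xi_4)\in[T,T+1]\times\mathcal S^4$ such that:

- the $\varpi_t(\xi_j)=(q_j,\zeta_j)$ are defined;
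- the $\xi_j$ are $e^{-C_0T}$-separated, and so are the $q_j$;
- $|\xi_1+\xi_2-\xi_3-\xi_4|\le\delta$.

In case (P), $\mathcal R$ contains a $\delta$-net of cardinality at most $C\delta^{-3d'-1}$. In case (M), given $\xi_1$ and $\xi_3$, the condition $|\xi_2+\xi_1-\xi_3|=1+O(\delta)$ confines $\xi_2$ to a slab of width $e^{CT}\delta$. This slab meets the sphere in measure at most $e^{CT}\delta^{1/2}$. So there is a net of cardinality at most $e^{CT}\delta^{-3d'-1/2}$.

A resonance forces $|dw(q_j)-\zeta_j|\le e^{CT}\delta$, for $j=1,\dots,4$, at some point of the net. For linear forms $\ell$, the polynomials
$$\ell(q-q_j)\prod_{j'\ne j}\frac{|q-q_{j'}|^2}{|q_j-q_{j'}|^2}$$
have degree at most $7$. They show that $P\mapsto(dP(q_j))_{j\le4}$ has a right inverse of norm at most $e^{CT}$. Conditioning on the $\omega_{n,l}$, each net point therefore has probability at most $e^{CT}\delta^{4d'}$.

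In both cases the total probability is at most $e^{CT}\delta^{1/2}$, with $C$ independent of $C_1$. This is summable in $T$ for large $C_1$. The Borel–Cantelli lemma and Fubini's theorem apply.

It remains to treat repeated indices. Lemma 2.1 covers every case except $2\xi_1-\xi_3-\xi_4$ with three distinct indices. In case (M) this vector has norm at least $\frac12|\xi_1-\xi_3|^2$. In case (P) the same argument applies, with $C\delta^{-2d-1}$ net points, each of probability at most $e^{CT}\delta^{3d}$. ∎

### Step 3. A fixed typical phase behaves like a randomized one

Let $n=\lceil|\log h|^2\rceil$ and $\psi_l=\psi_{n,l}$. For $\theta\in(\mathbb R/2\pi\mathbb Z)^{M_n}$ put
$$b_{w,\theta}=a\sum_le^{i\theta_l}\,\psi_l\circ q_w.$$
Let $\tau_w=e^{-v/4}$, computed for $(a,\phi_w)$, and define
$$H_0(w)=\mathcal D_h\big(U_h(t)(ae^{i\phi_w/h}),\tau_w\big),\qquad H(w,\theta)=\mathcal D_h\big(U_h(t)(b_{w,\theta}e^{i\phi_w/h}),\tau_w\big).$$
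Let $\bar H(w)$ be the mean of $H(w,\cdot)$. We claim that for each $\varepsilon>0$, all small $h$ and every $t$,
$$\operatorname{Prob}\big(|H_0-\bar H|>2\varepsilon\big)\le4e^{-c'\varepsilon^2|\log h|^2}.\tag{3.3}$$

The functions $a\,\psi_l\circ q_w$ have disjoint supports and squared $L^2$ norms at most $C/n$. By unitarity and (2.4), $H(w,\cdot)$ is $Cn^{-1/2}$-Lipschitz for the Euclidean distance. An $L$-Lipschitz function on $[0,2\pi]^M$ deviates from its mean by more than $\varepsilon$ with probability at most $2e^{-c'\varepsilon^2/L^2}$, independently of $M$ [L]. Hence $|H(w,\theta)-\bar H(w)|>\varepsilon$ for a proportion at most $2e^{-c'\varepsilon^2n}$ of the $\theta$.

Condition on all coefficients in (3.1) except those of the $\psi_l$. These are uniform in a cube of side $2\varepsilon_0e^{-n^{1/4}}=h^{o(1)}$. Cover it by grid cubes of side $2\pi h$. For small $h$, their total volume is at most twice that of the large cube.

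If $w$ corresponds to the corner of a grid cube, its points are $w'=w+h\sum\theta_l\psi_l$ with $\theta\in[0,2\pi]^{M_n}$. By (3.2),
$$\phi_{w'}/h=\phi_w/h+\sum_l\theta_l\,\psi_l\circ q_w+O(hn^4),\qquad b_{w',\theta'}=b_{w,\theta'}+O(hn^4).$$
Outside a set of volume $o(1)$, one of the $\psi_l$ equals $1$. So, up to errors tending uniformly to $0$ in $L^2$,
$$ae^{i\phi_{w'}/h}=b_{w,\theta}\,e^{i\phi_w/h},\qquad b_{w',\theta'}\,e^{i\phi_{w'}/h}=b_{w,\theta+\theta'}\,e^{i\phi_w/h}.$$
Also $\tau_{w'}=\tau_w+o(1)$. Thus $H_0(w')=H(w,\theta)+o(1)$ and $\bar H(w')=\bar H(w)+o(1)$. Applying the concentration bound in each grid cube proves (3.3).

Now use the grid $h_k=k^{-1/2}$, $t\in h_k^2\mathbb Z\cap[0,h_k^{-1}]$. By (3.3) and Borel–Cantelli, almost surely $H_0-\bar H\to0$ along this grid, uniformly in $t$. This holds simultaneously for countably many $\chi$ and an $L^2$-dense countable set of $a$. By (2.4) it then holds for all $a$.

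Given any $(h,t)$ with $t\le c|\log h|$, choose a grid point $(h_k,t')$ with $|h^{-1}-h_k^{-1}|=O(h)$ and $|th-t'h_k|=O(h^3)$. Then $t'=t+o(1)$. Since $\|\Delta f_h\|_{L^2}=O(h^{-2})$, the two evolved states differ by $O(h)$ in $L^2$. Replacing $\mathcal D_h$ by $\mathcal D_{h_k}$ dilates $\chi$ and the averaging ball by factors $1+o(1)$, which costs $o(1)$.

It therefore suffices to prove that $\bar H(w)\to0$ when $h\to0$, $t\to\infty$ and $t\le2c|\log h|$.

### Step 4. The randomized state

Fix $w$ satisfying Step 1, and satisfying Lemma 3.1 for almost every $x$. By (2.4) we may assume that $K=\operatorname{supp}a$ is regular. The $C^{k_0}$ norm of $b_{w,\theta}$ is $h^{o(1)}$ at most. So for small $c$, (2.5) applies to this amplitude with error $o(1)$, and with $S$ replaced by
$$S_\theta=\operatorname{Re}\sum_le^{i\theta_l}Z_l,\qquad Z_l=\sum_j\psi_l(q_j)z_j.$$
Put $v_l=\sum_j\psi_l(q_j)^2p_j$. All limits below are in measure in $x$.

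First, $\sum v_l\to v$, since by change of variables
$$\int_{\mathcal U}\Big(\sum p_j-\sum v_l\Big)dx\le C\int|a|^2\Big(1-\sum\psi_l^2\circ q_w\Big)dy\to0.$$
Second, $\max v_l\to0$. To see this, take finitely many cutoffs $\vartheta$ on $\Sigma$ with $\|a\,\vartheta\circ q_w\|_{L^2}^2\le\varepsilon$, such that the interiors of the sets $\{\vartheta=1\}$ cover $\Sigma$. For large $n$, each $\psi_l$ is at most some $\vartheta$. Lemma 2.3 for the amplitudes $a\,\vartheta\circ q_w$ gives $\max v_l\le C\varepsilon+o(1)$.

Each $j$ contributes to at most one $Z_l$. By (2.6) and Lemmas 2.1 and 3.1, the following hold up to errors whose absolute values sum to at most $e^{Ct}/R$:
$$\mathbb EZ_l\bar Z_{l'}=\delta_{ll'}v_l,\qquad\mathbb E|Z_l|^4\le2v_l^2,\qquad\mathbb E|Z_l|^2|Z_{l'}|^2=v_lv_{l'}\quad(l\ne l').$$
For small $c$, $e^{Ct}/R\to0$. If $(Z_l')$ is an independent copy of $(Z_l)$, it follows that
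$$\sum\mathbb E|Z_l|^4\to0,\qquad\mathbb E\Big|\sum|Z_l|^2-v\Big|^2\to0,\qquad\mathbb E\Big|\sum Z_l\bar Z'_l\Big|^2\to0.$$
The mean of $e^{i\operatorname{Re}(e^{i\theta}Z)}$ over the circle is the Bessel function $J_0(|Z|)=e^{-|Z|^2/4}+O(|Z|^4)$. With $d\theta$ normalized, we obtain
$$\int\mathbb Ee^{iS_\theta}d\theta=\mathbb E\prod_lJ_0(|Z_l|)\to e^{-v/4},$$
$$\int|\mathbb Ee^{iS_\theta}|^2d\theta=\mathbb E\prod_lJ_0(|Z_l-Z_l'|)\to e^{-v/2}.$$
Hence $\int|\mathbb Ee^{iS_\theta}-e^{-v/4}|^2d\theta\to0$. Bounded convergence gives $\bar H(w)\to0$, which proves Theorem 1. ∎

## 4. Resonances persist to all orders

From now on $\phi$ is monochromatic, $K=\operatorname{supp}a$ is regular, and $t\to\infty$ with $t=o(|\log h|)$. Put
$$\epsilon=R^{-1/4},\qquad k_h=\lfloor(|\log h|/t)^{1/2}\rfloor\to\infty.$$
Call $\mathbf n\in\mathbb Z^N$ *resonant at $x$* if $|\sum n_j\xi_j|\le\epsilon$. A monomial in the $z_j,\bar z_j$ is a constant times $e^{i\sum n_j\xi_j\cdot Y}$. If $\mathbf n$ is not resonant, (2.6) bounds its mean by $CR^{-3/4}$ times its modulus. As $N=h^{-o(1)}$, the non-resonant monomials of any fixed degree have total mean $o(1)$.

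Cover $\overline{\mathcal U}$ by finitely many small coordinate cubes, isothermal if $d=2$. Let $T_j$ be the Taylor series of $\phi_j-\phi_j(x)$ at $x$, and $T_j^m$ its truncation at order $m$. By Lemma 2.2, $|T_j^m|\le C_m$.

**Lemma 4.1.** *For every $m$ there is $\beta_m>0$ such that, for $x$ outside a set of measure $o(1)$, every resonant $\mathbf n$ with $|\mathbf n|_1\le k_h$ satisfies $|\sum n_jT_j^m|\le h^{\beta_m}$.*

*Proof.* If $|\partial_l^2f|\le L$ on a cube, with $L\ge1$, then for $0<\eta<1$
$$\big|\{|f|\le\eta,\ |\partial_lf|>\eta^{1/3}\}\big|\le CL\eta^{1/3}.$$
Indeed, cut each line in the $l$-th direction into intervals of length $\eta^{1/3}/(2L)$. On an interval meeting the set, $|\partial_lf|\ge\eta^{1/3}/2$, so that interval contributes at most $4\eta^{2/3}$.

Apply this successively to the derivatives of $\sum n_j\phi_j$ of orders $1,\dots,m-1$, with $L=C_mk_h$ and $\eta=C\epsilon,(C\epsilon)^{1/3},\dots$. The exceptional set for one $\mathbf n$ has measure at most a fixed positive power of $h$. By Lemma 2.1 for a neighbourhood of $K$, at most $e^{Ct}$ branches occur over a cube, and each is defined on the whole cube. So there are at most $(2e^{Ct}+1)^{k_h}=h^{-o(1)}$ combinations to consider. ∎

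A diagonal argument gives sets $\mathcal G_h\subset\mathcal U$, with complements of measure $o(1)$, with the following property. For every choice $x=x_h\in\mathcal G_h$, the conclusion of Lemma 4.1 holds for each fixed $m$ and small $h$, and $\sum p_j\delta_{\xi_j}\to|\hat\chi|^2\lambda$. Fix such a choice. By (2.5), Theorems 2 and 3 reduce to
$$\mathbb Ee^{iS}\to e^{-v/4}.\tag{4.1}$$
The *independent model* will mean that the $z_j$ are replaced by independent variables with the same moduli and uniform arguments.

## 5. Proof of Theorem 2

**Resonances annihilate polynomials.** Follow two different branches backwards from a lift of $x$. By Lemma 2.1(3), they end at distance at least $r_0$ from each other, on a sphere of radius $t$. Together with Lemma 2.3, this gives
$$|\xi_j-\xi_{j'}|\ge ce^{-t}\quad(j\ne j'),\qquad p_j\le Ce^{-(d-1)t}.\tag{5.1}$$

The eigenvalues of $\nabla^2\phi_j$ on $\nabla\phi_j^\perp$ are positive solutions of $k'=1-k^2$. Hence $E_j=\nabla^2\phi_j-(g-d\phi_j^2)$ is $O(e^{-2t})$ on $B(x,r_0)$. All its derivatives are bounded by Lemma 2.2. Interpolation gives $|\nabla^mE_j(x)|\le C_me^{-1.9t}$ for every $m$.

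In the ball model centred at $x$, consider the Busemann function
$$B_\xi(u)=\log\frac{|u+\xi|^2}{1-|u|^2}.$$
It has unit gradient in the direction $\xi$ at $x$, and it satisfies $\nabla^2B_\xi=g-dB_\xi^2$. Differentiating the two Hessian equations shows inductively that the derivatives of $\phi_j-B_{\xi_j}$ at $x$, of each positive order, are $O(e^{-1.9t})$.

The degree-$m$ Taylor term of $B_\xi$ is a nonzero multiple of $(u\cdot\xi)^m$ plus terms of lower degree in $\xi$. Also $\Delta B_\xi=d-1$. By induction, every polynomial $P(\xi)$ on the sphere is a linear combination of positive-order Taylor coefficients of $B_\xi$. Lemma 4.1 therefore gives, for resonant $\mathbf n$ with $|\mathbf n|_1$ bounded,
$$\Big|\sum_jn_jP(\xi_j)\Big|\le C_Pe^{-1.9t}.\tag{5.2}$$

Fix disjoint closed sets $I_1,\dots,I_L\subset S^{d-1}$ with null boundaries, and put
$$Z_l=\sum_{\xi_j\in I_l}z_j,\qquad X_l=\operatorname{Re}Z_l,\qquad v_l=\sum_{\xi_j\in I_l}p_j.$$

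**Claim A.** *If all $s_l\in\{0,1,2\}$, then $\mathbb E\prod X_l^{s_l}$ agrees with the independent model up to $o(1)$.*

A monomial in this product determines a measure $\sigma=\sum n_j\delta_{\xi_j}=\sum_l\sigma_l$, where $\sigma_l$ is supported in $I_l$ and has total variation at most $2$. We must show that $\mathbf n$ is not resonant if $\sigma\ne0$.

Let $\|\cdot\|_*$ be the norm dual to $C^1(S^{d-1})$, and choose $l$ maximizing $\|\sigma_l\|_*$. Either $\sigma_l$ has nonzero integer mass, or $\sigma_l=\delta_{\xi_j}-\delta_{\xi_{j'}}$. In both cases $\|\sigma_l\|_*\ge ce^{-t}$, by (5.1).

Let $\vartheta_l$ be smooth, equal to $1$ on $I_l$ and to $0$ on the other sets. Then one of the functions $f=\vartheta_l,\vartheta_l\xi^{(1)},\dots,\vartheta_l\xi^{(d)}$, where the $\xi^{(k)}$ are the coordinates, satisfies $|\sigma(f)|\ge c_1\|\sigma_l\|_*$. Approximate these finitely many functions, once and for all, by polynomials within $c_1/(2L)$ in $C^1$. One of the polynomials satisfies $|\sigma(P)|\ge\frac12c_1\|\sigma_l\|_*\ge ce^{-t}$. This is incompatible with (5.2), which proves the claim.

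**Claim B.** $\mathbb E|Z_l|^4\le2v_l^2+o(1)$.

Consider a resonant combination $\xi_1+\xi_2-\xi_3-\xi_4$, with repetitions allowed, whose two index pairs differ. By (5.1) the pairs have no common index. So $\eta=\xi_3-\xi_1$ and $\eta'=\xi_4-\xi_1$ have norm at least $ce^{-t}$.

Applying (5.2) to polynomials of degree at most $2$ gives
$$\xi_2-\xi_1=\eta+\eta'+O(e^{-1.9t}),\qquad\eta\otimes\eta'+\eta'\otimes\eta=O(e^{-1.9t}).$$
Thus $|\eta||\eta'|\le Ce^{-1.9t}$, and all four directions lie within $Ce^{-0.9t}$ of each other. By (5.1), each index belongs to at most $Ce^{0.3(d-1)t}$ such quadruples. Their total contribution is at most
$$Ce^{0.3(d-1)t}\sum p_j^2\le Ce^{-0.7(d-1)t}.$$
Quadruples with equal index pairs contribute at most $2v_l^2$. This proves the claim.

**Conclusion.** We use the product method of Salem–Zygmund and McLeish [Mc]. Refine the family $(I_l)$ as $h\to0$, so slowly that the sum of all errors in Claims A and B still tends to $0$, while $\max v_l\to0$ and $\sum v_l\to v$. Then $S-\sum X_l\to0$ in $L^2$, $\sum\mathbb EX_l^4\to0$, and $\sum X_l^2\to v/2$ in $L^2$.

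By Claim A, $\Pi=\prod(1+iX_l)$ satisfies $\mathbb E\Pi\to1$ and $\mathbb E|\Pi|^2\le e^{v/2}+o(1)$. For small $s$ we have $e^{is}=(1+is)e^{-s^2/2+O(|s|^3)}$. Hence $e^{i\sum X_l}-e^{-v/4}\Pi\to0$ in probability. This difference is bounded in $L^2$, so its mean tends to $0$. This proves (4.1). ∎

## 6. Proof of Theorem 3

Here we do not exclude long resonances. Instead, we use Lemma 4.1 to show that the law of $(z_j)$ has many approximate symmetries. Deducing Gaussianity from such symmetries is in the spirit of the Foiaş–Strătilă theorem [FS].

Choose $c$ so small that $N\le e^{Ct}\le|\log h|^{1/4}$. Then $N\le k_h$ for small $h$.

### 6.1 Moments of order two and four

The combination $\xi_j-\xi_{j'}$ is non-resonant for $j\ne j'$, by Lemma 2.1. The combination $\xi_j+\xi_{j'}$ is non-resonant by Lemma 4.1, because $\Delta(\phi_j+\phi_{j'})\ge2k_*$.

For unit complex numbers $\eta_1,\dots,\eta_4$ with sum $s$,
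$$(\eta_1+\eta_2)(\eta_1+\eta_3)(\eta_1+\eta_4)=\eta_1^2s+\eta_1\eta_2\eta_3\eta_4\,\bar s.$$
Suppose the $\eta$'s are of the form $\pm\xi_j$ and $|s|<\epsilon^3/2$. Then one pair has sum of modulus less than $\epsilon$, so it consists of one index with opposite signs. The same then holds for the other pair.

By (2.6), **all moments of order $2$ and $4$ of the $z_j,\bar z_j$ agree with the independent model, with total error $O(N^4R^{-1/4})=o(1)$.**

### 6.2 The Taylor series span a large space

Write the metric as $\rho|du|^2$ in a complex isothermal coordinate $u$. Nonzero curvature at $0$ means that $\partial_u\partial_{\bar u}\log\rho(0)\ne0$.

**Lemma 6.1.** *Assume the curvature at $0$ is nonzero, and let $W\subset\mathbb C[[u,\bar u]]$ be a finite-dimensional subspace. Then $p=\varphi_u(0)$ takes finitely many values on the solutions $\varphi\in W$ of the eikonal equation $4\varphi_u\varphi_{\bar u}=\rho$.*

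*Proof.* The solutions form an algebraic subset of $W$. If the lemma fails, this set contains an irreducible curve on which $p$ is not constant. The coefficients of $\varphi$ are meromorphic functions on the smooth projective model of this curve, and they span a finite-dimensional space.

So at any point of the model, with local parameter $s$, we can write
$$\varphi_u=s^{k}(A_0+O(s)),\qquad\varphi_{\bar u}=s^{k'}(B_0+O(s)),$$
where $k,k'\in\mathbb Z$ and $A_0,B_0$ are nonzero power series. Since $A_0B_0\ne0$, the equation forces $k+k'=0$ and $4A_0B_0=\rho$. In particular $A_0(0)\ne0$, so $p$ has order exactly $k$.

The coefficients of $\varphi_u/p$ thus have no poles, and are constant. Hence $\varphi_u=pA$ and $\varphi_{\bar u}=p^{-1}B$, with fixed series $A$ and $B=\rho/(4A)$. Equality of mixed derivatives gives $p^2A_{\bar u}=B_u$. As $p$ is not constant, $A_{\bar u}=B_u=0$. Then $\rho=4A(u)B(\bar u)$ has zero curvature, a contradiction. ∎

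The *weight* of a set of indices is the sum of its $p_j$.

**Lemma 6.2.** *Fix $\eta>0$ and $n\ge1$. There are $m$ and $C'$ such that the following holds for small $h$. After discarding indices of total weight less than $\eta$, the others admit a total order $\prec$ and real linear forms $\ell_j$ with*
$$\|\ell_j\|\le C',\qquad\ell_j(T_j^m)=1,\qquad\sum_{j'\prec j}p_{j'}\,\ell_j(T_{j'}^m)^2\le\frac{v+1}n.$$

*Proof.* We first show that there are $m$ and $\delta>0$ such that, for small $h$ and every set $A$ of weight at least $\eta$, the matrix $\sum_{j\in A}p_jT_j^m\otimes T_j^m$ has at least $n$ eigenvalues $\ge\delta$.

Otherwise take counterexamples with $h\to0$, $m\to\infty$ and $\delta\to0$. The $T_j$ lie in a compact set for the product topology. Along a subsequence, $x_h\to x_\infty$ in one chart, and $\sum_Ap_j\delta_{T_j}$ converges to a measure $\sigma$ of mass at least $\eta$. Its support consists of formal solutions of the eikonal equation at $x_\infty$.

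By eigenvalue interlacing, $\int T^m\otimes T^m\,d\sigma$ has rank less than $n$ for every $m$. So $\operatorname{supp}\sigma$ spans a space of dimension less than $n$. By Lemma 6.1, the direction marginal of $\sigma$ has finite support. But this marginal is dominated by the non-atomic measure $|\hat\chi|^2\lambda$, a contradiction.

For a set $A$ of weight at least $\eta$, the eigenvectors give linear forms $f_1,\dots,f_n$ of norm at most $\delta^{-1/2}$ that are orthonormal in $L^2(\sum_Ap_j\delta_{T_j^m})$. Put $\Lambda_j=\sum_rf_r(T_j^m)^2$. Since $\sum_Ap_j\Lambda_j=n$, some $j\in A$ has $\Lambda_j\ge n/(v+1)$. The form
$$\ell_j=\Lambda_j^{-1}\sum_rf_r(T_j^m)f_r$$
has bounded norm, takes the value $1$ at $T_j^m$, and has squared $L^2$ norm $\Lambda_j^{-1}$.

Start with $A$ equal to the set of all indices. Declare this $j$ the largest element of $A$, remove it, and repeat until the remaining weight is less than $\eta$. ∎

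### 6.3 An integration by parts

Let $B$ be a set of indices and $S_B=\operatorname{Re}\sum_{j'\in B}z_{j'}$. Fix $m$, and let $\ell$ be a real linear form of bounded norm. We claim that, uniformly in $B$, $j$ and $\ell$,
$$\ell(T_j^m)\,\mathbb E\big[e^{iS_B}\operatorname{Re}z_j\big]=i\,\mathbb E\Big[e^{iS_B}\operatorname{Im}z_j\sum_{j'\in B}\ell(T_{j'}^m)\operatorname{Im}z_{j'}\Big]+o(1/N).\tag{6.1}$$

Let $\partial_\ell$ be the generator of the rotations $z_{j'}\mapsto e^{is\ell(T_{j'}^m)}z_{j'}$. Then (6.1) says that $\mathbb E\,\partial_\ell(e^{iS_B}\operatorname{Im}z_j)=o(1/N)$.

Expand the exponential. The operator $\partial_\ell$ multiplies a monomial by $i\ell(\sum n_{j'}T_{j'}^m)$. For resonant monomials of degree at most $k_h$, Lemma 4.1 makes this factor $O(h^{\beta_m})$. For non-resonant ones, (2.6) applies. Since $\sum|z_{j'}|\le C\sqrt N$, the monomials of degree at most $k_h$ contribute
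$$O\big((h^{\beta_m}+k_hR^{-3/4})\,e^{C\sqrt N}\big).$$
The others contribute at most $C\sum_{s\ge k_h}(s+1)(C\sqrt N)^s/s!=O(2^{-k_h})$. Both bounds are $o(1/N)$, because $N\le k_h\le|\log h|^{1/2}$. This proves (6.1).

### 6.4 Lindeberg's argument

Fix $\eta$, $n$ and a perfect square $L$. Constants below are independent of these parameters, while the $o(1)$ terms may depend on them.

Apply Lemma 6.2. Since $\max p_j\to0$, we can cut the ordered indices into $L$ consecutive blocks of weights $v_l\le C/L$. Let $X_l$ be the sum of $\operatorname{Re}z_j$ over block $l$, and put $S_l=X_1+\dots+X_l$.

Sum (6.1) over $j$ in block $l$, with $\ell=\ell_j$ and with $B$ the union of the earlier blocks. Cauchy–Schwarz and §6.1 give
$$\big|\mathbb E[e^{iS_{l-1}}X_l]\big|^2\le\frac14\sum_j\sum_{j'\prec j}p_jp_{j'}\,\ell_j(T_{j'}^m)^2+o(1)\le\frac Cn+o(1).\tag{6.2}$$

Put $H_l=\exp(iS_l+\frac14(v_1+\dots+v_l))$, $H_0=1$ and $V_l=X_l^2-v_l/2$. By §6.1, $\mathbb EX_l^4\le CL^{-2}+o(1)$. Taylor expansion of $H_l-H_{l-1}=H_{l-1}(e^{iX_l+v_l/4}-1)$ gives
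$$\mathbb EH_L-1=i\sum_l\mathbb E[H_{l-1}X_l]-\frac12\sum_l\mathbb E[H_{l-1}V_l]+O(L^{-1/2})+o(1).$$
By (6.2), the first sum is $O(Ln^{-1/2})+o(1)$.

For the second sum, §6.1 shows that, up to $o(1)$, the $V_l$ are orthogonal, $\|V_l\|_2\le C/L$, and $\|H_l-H_{l'}\|_2\le C(|l-l'|/L)^{1/2}$. Divide the blocks into $\sqrt L$ consecutive groups of $\sqrt L$ blocks. In each group replace $H_{l-1}$ by its first value. This costs $O(L^{-1/4})$ in total. Since the $H_l$ are bounded, each group then contributes at most $C\|\sum_{\rm group}V_l\|_2=O(L^{-3/4})$. So the second sum is $O(L^{-1/4})+o(1)$.

Finally, the discarded indices contribute at most $\sqrt\eta+o(1)$ to $S$ in $L^2$. Therefore
$$\limsup_{h\to0}|\mathbb Ee^{iS}-e^{-v/4}|\le C\big(\sqrt\eta+L^{-1/4}+Ln^{-1/2}\big).$$
Let $n\to\infty$, then $L\to\infty$, then $\eta\to0$. This proves (4.1) and Theorem 3. ∎

## References

[A] D. V. Anosov, *Geodesic flows on closed Riemannian manifolds of negative curvature*, Proc. Steklov Inst. Math. 90 (1967).

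[Be] M. V. Berry, *Regular and irregular semiclassical wavefunctions*, J. Phys. A 10 (1977).

[E] P. Eberlein, *When is a geodesic flow of Anosov type? I*, J. Differential Geom. 8 (1973).

[FS] C. Foiaş and Ş. Strătilă, *Ensembles de Kronecker dans la théorie ergodique*, C. R. Acad. Sci. Paris 267 (1968).

[HSY] B. Hunt, T. Sauer and J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

[IR] M. Ingremeau and A. Rivera, *How Lagrangian states evolve into random waves*, J. Éc. polytech. Math. 9 (2022), 177–212.

[IV] M. Ingremeau and M. Vogel, *Emergence of Gaussian fields in noisy quantum chaotic dynamics*, arXiv:2306.11617.

[L] M. Ledoux, *The Concentration of Measure Phenomenon*, Amer. Math. Soc., 2001.

[Mc] D. L. McLeish, *Dependent central limit theorems and invariance principles*, Ann. Probab. 2 (1974).

[MF] V. P. Maslov and M. V. Fedoriuk, *Semi-Classical Approximation in Quantum Mechanics*, Reidel, 1981.

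[S] R. Schubert, *Semiclassical behaviour of expectation values in time evolved Lagrangian states for large times*, Comm. Math. Phys. 256 (2005).
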